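\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\M}{\mathcal M}
\newcommand{\W}{\mathcal W}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}

\title{The support of SRB measures for transitive Anosov actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Guedes Bonthonneau, Guillarmou and Weich proved that a transitive Anosov $\R^\kappa$ action has a unique SRB measure for each Weyl chamber, and that this measure has full support if a cone in the chamber acts transitively. We remove the cone hypothesis for a class of totally Anosov actions containing the totally Cartan and the totally nonsymplectic ones. We then show that it cannot be removed in general: there is an Anosov $\R^2$ action in dimension six for which almost every orbit is dense and the SRB measure lives on a hypersurface. This dimension is the smallest possible.
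\end{abstract}

\maketitle

\section*{Introduction}

Let $\tau$ be a smooth, locally free Anosov action of $\R^\kappa$ on a closed manifold $\M$, and let $\W$ be one of its Weyl chambers (definitions are recalled in Section~\ref{sec:prelim}). Suppose that $\tau$ is transitive, that is, it has a dense orbit. By \cite[Theorem 1]{GGW}, exactly one invariant probability measure $\mu_\W$ has absolutely continuous conditionals on the stable leaves. This \emph{SRB measure} is ergodic. For $f\in C^0(\M)$, a proper open subcone $\mc C\subset\W$ truncated at height $T$, and Lebesgue almost every $x$, it satisfies
\begin{equation}\label{eq:average}
\mu_\W(f)=\lim_{T\to\infty}\frac1{|\mc C_T|}\int_{\mc C_T}f(\tau(-A)x)\,dA .
\end{equation}
The same theorem gives $\supp\mu_\W=\M$ under a further hypothesis, \emph{positive transitivity}: there is a proper subcone $\mc C$ such that for all nonempty open sets $O,O'$, some $A\in\mc C$ has $\tau(A)O\cap O'\ne\emptyset$. This is the \emph{cone transitivity} of \cite{SV}. The purpose of this article is to decide whether that hypothesis is needed.

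Recall that $\tau$ is \emph{totally Anosov} if its Anosov elements are dense. The directions transverse to the orbits then split into coarse Lyapunov bundles $E^\beta$, indexed by a finite set $\Delta$ of unit linear forms on $\R^\kappa$.

\begin{theorem}\label{thm:support}
Let $\tau$ be a transitive, smooth $\R^\kappa$ Anosov action satisfying one of the following conditions:
\begin{enumerate}
\item $\tau$ is totally Anosov, and $\dim E^\beta=1$ whenever both $\beta$ and $-\beta$ belong to $\Delta$;
\item some Anosov element has a one-dimensional stable or unstable bundle.
\end{enumerate}
Then $\supp\mu_\W=\M$ for every Weyl chamber $\W$, and $\tau$ is positively transitive.
\end{theorem}

Condition (1) covers the totally Cartan actions, where all $E^\beta$ are lines. It also covers the totally nonsymplectic ones, where $\Delta\cap-\Delta=\emptyset$.

For Anosov flows the two notions of transitivity agree. In higher rank an orbit may recur only along non-hyperbolic directions, where the closing lemma gives no information. For this reason the classification of Spatzier and Vinhage \cite{SV} and the Anosov alternative of \cite{LMV} assume cone transitivity, while \cite{CRH,Hum} work with minimal strong foliations. The closest earlier result is due to Barbot and Maquera \cite{BM}: under (2), cone transitivity is automatic if $\dim\M>\kappa+2$. So (2) is new only in dimension $\kappa+2$, where transitivity has to be assumed because of \cite{FW}. The main content of Theorem~\ref{thm:support} is (1), which removes cone transitivity from the results of \cite{SV} on smooth $\R^\kappa$ actions. For instance, their Main Theorem now yields:

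\begin{cor}
Let $\tau$ be a transitive, smooth, totally Cartan $\R^\kappa$ action. If no finite cover of $\tau$ has a non-Kronecker smooth rank one factor, then $\tau$ is smoothly conjugate to an affine action, up to a finite cover.
\end{cor}

One would like Theorem~\ref{thm:support} to hold for all transitive Anosov actions. The second main result says that it does not. To our knowledge, no transitive Anosov action that fails to be cone transitive was known.

\begin{theorem}\label{thm:example}
For every $\kappa\geq2$ there is a real analytic $\R^\kappa$ Anosov action on a closed manifold of dimension $\kappa+4$ with the following properties.
\begin{enumerate}
\item Every invariant Borel set has zero or full Lebesgue measure. In particular almost every orbit is dense.
\item For every Weyl chamber $\W$, the supports of $\mu_\W$ and $\mu_{-\W}$ are disjoint closed hypersurfaces. Their union carries all invariant probability measures, hence all compact orbits. The action is not positively transitive.
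\item The action is Cartan: transversally to the orbits, $T\M$ is a sum of line bundles, each of which is an intersection of stable bundles of Anosov elements.
\end{enumerate}
There is also an $\R^3$ Anosov action in dimension ten that satisfies \textup{(1)} on every connected finite cover, and \textup{(2)} with submanifolds of codimension two.
\end{theorem}

Thus ``totally Cartan'' cannot be weakened to ``Cartan'' in Theorem~\ref{thm:support}. Conversely, Theorem~\ref{thm:support}(2) shows that the dimension $\kappa+4$ is optimal. We do not settle the case of totally Anosov actions having an opposite pair $E^{\beta},E^{-\beta}$ with $\dim E^\beta\geq2$.

The non-algebraic actions of Vinhage \cite{Vin} are cone transitive time changes of products of flows. In Theorem~\ref{thm:example} the compact orbits are not dense, so the action is not even orbit equivalent to a cone transitive one. The construction also produces a counterexample to the Katok--Spatzier conjecture for the group $\R\times\Z$, a case left open in \cite{SV}; see Proposition~\ref{prop:KS} for the precise meaning.

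Let us indicate the tools. Theorem~\ref{thm:support} uses two classical ideas: invariant affine structures on one-dimensional leaves, as in \cite{BM}, and the nearly isometric action of $\ker\beta$ on $E^\beta$, which goes back to Katok and Spatzier \cite{KS}. We use them to show that all discs tangent to $E^\beta$ grow at the same rate. A proper attractor would then have different entropies in forward and backward time. Theorem~\ref{thm:example} uses the geodesic flow along a foliation of a solvmanifold by hyperbolic leaves. Foliated flows of this kind appear in the study of horocycle flows \cite{MMV,AD}. The new observation is that, in higher rank, they are part of a transitive Anosov action.

\medskip
\textbf{Outline of the paper.} Section~\ref{sec:prelim} gathers the facts we need on attractors and invariant foliations. Theorem~\ref{thm:support} is proved in Section~\ref{sec:support} and Theorem~\ref{thm:example} in Section~\ref{sec:example}; these two sections are independent. Section~\ref{sec:KS} treats the $\R\times\Z$ action.

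\section{Anosov actions, attractors and coarse Lyapunov foliations}\label{sec:prelim}

\subsection{Anosov actions and their attractors}

Fix a Riemannian metric on $\M$ and let $E_0$ be the bundle tangent to the orbits. An element $A\in\R^\kappa$ is \emph{Anosov} if there is a continuous invariant splitting $T\M=E_0\oplus E_s\oplus E_u$ such that the flow $\tau(tA)$ uniformly contracts $E_s$ and uniformly expands $E_u$. We exclude the case $T\M=E_0$. Both $E_s$ and $E_u$ are then nonzero, since a diffeomorphism of $\M$ cannot shrink the total volume. The \emph{Weyl chambers} are the components of the set of Anosov elements. They are open convex cones on which the splitting is constant. A subcone $\mc C\subset\W$ is \emph{proper} if $\overline{\mc C}\setminus\{0\}\subset\W$. We write $W^s,W^u,W^{ws},W^{wu}$ for the strong and weak foliations of a chamber. For any foliation $W$, $W_r(x)$ is the ball of radius $r$ in the leaf $W(x)$. ``Invariant'' refers to the whole action.

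\emph{Until the end of Section~\ref{sec:support}, $\tau$ is transitive.} In order to work in forward time, put
\[
\Lambda(\W):=\supp\mu_{-\W},\qquad U(\W):=\bigcup_{x\in\Lambda(\W)}W^s(x),
\]
where the foliations are those of $\W$. By \cite[Lemma 2.6]{GGW}, $\Lambda(\W)$ is a union of leaves of $W^{wu}$ and $U(\W)$ is open. The set $U(\W)$ is a union of leaves of $W^{ws}$, and is dense by transitivity.

Fix a proper open subcone of $\W$. Call $x$ \emph{typical} if every point of $\Lambda(\W)$ is a limit of points $\tau(A_n)x$ with $A_n\to\infty$ in this subcone. Typical points are dense by \eqref{eq:average}, and they form a union of stable leaves.

\begin{lemma}\label{lem:attr}
Let $\W,\W'$ be Weyl chambers.
\begin{enumerate}
\item A nonempty closed invariant union of unstable leaves of $\W$ contains $\Lambda(\W)$.
\item Either $\Lambda(\W)\subset\Lambda(\W')$, or $\Lambda(\W)\cap U(\W')=\emptyset$.
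\item If $\Lambda(-\W)\subset\Lambda(\W)$, then the SRB measures of all chambers have full support and $\tau$ is positively transitive.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $y$ lie in such a set and let $x$ be a typical point near $y$. Then $W^s(x)$ meets $W^{wu}(y)$, so the set contains a typical point.

(2) If the open invariant set $U(\W')$ meets $\Lambda(\W)$, it has full $\mu_{-\W}$-measure by ergodicity. Its points converge to $\Lambda(\W')$ under the flow of any element of $\W'$. Poincar\'e recurrence gives $\mu_{-\W}(\Lambda(\W'))=1$.

(3) The set $\Lambda(\W)$ contains the unstable leaves of $\W$ through $\Lambda(-\W)$. Their union is the dense set $U(-\W)$, so $\Lambda(\W)=\M$. By (2), $\Lambda(\W')=\M$ for all $\W'$. The density of typical points now gives positive transitivity.
\end{proof}

\subsection{Coarse Lyapunov foliations}

In this subsection $\tau$ is totally Anosov. The following facts are standard (see \cite{SV}). We include the arguments to make clear that they do not rely on cone transitivity.

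\begin{lemma}\label{lem:weights}
There are a finite set $\Delta$ of unit linear forms and a continuous invariant splitting $T\M=E_0\oplus\bigoplus_{\beta\in\Delta}E^\beta$, with $E^\beta\neq0$, such that $\tau(tA)$ uniformly contracts $E^\beta$ whenever $\beta(A)<0$. Moreover, uniformly on $\M$,
\begin{equation}\label{eq:subexp}
\|d\tau(\pm tB)|_{E^\beta}\|\leq e^{o(t)}\quad\text{as }t\to+\infty,\qquad\text{for each }B\in\ker\beta .
\end{equation}
\end{lemma}

\begin{proof}
The projections of the splitting of an Anosov element commute with the action. They therefore preserve the stable and unstable bundles of any other Anosov element. Refining finitely many times, we get a splitting in which each summand other than $E_0$ is contracted or expanded by every Anosov element. The elements contracting a given summand form an open convex cone $\mc C$ such that $\mc C\cap-\mc C=\emptyset$ and $\mc C\cup-\mc C$ is dense. So $\mc C$ is a half-space, and we group the summands according to their half-spaces. For \eqref{eq:subexp}, write $B=(B+\eps A)-\eps A$ with $\beta(A)<0$ and $\eps$ small.
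\end{proof}

The chambers are thus the components of the complement of $\bigcup_\beta\ker\beta$. For $I\subset\Delta$ put $E^I=\bigoplus_{\beta\in I}E^\beta$. Say that $\beta\in I$ is \emph{extremal} in $I$ if some $B\in\ker\beta$ has $\gamma(B)<0$ for all other $\gamma\in I$. Say that $I$ is \emph{admissible} if it is obtained from a set $\{\beta\,|\,\beta(A)<0\}$, with $A$ Anosov, by successively deleting extremal elements. An admissible set spans a pointed cone, so it has at least two extremal elements when $|I|\geq2$. Hence all singletons are admissible.

\begin{lemma}\label{lem:fol}
For admissible $I$, the bundle $E^I$ is tangent to an invariant continuous foliation $W^I$ with uniformly smooth leaves, and every curve tangent to $E^I$ stays in a leaf. Let $\beta$ be extremal in $I$ and $I'=I\setminus\{\beta\}$. Then $W^{I'}$ is uniformly smooth inside the leaves of $W^I$. If $y\in W^I_L(x)$, then $W^\beta(x)\cap W^{I'}(y)$ is a single point, whose leafwise distances to $x$ and $y$ are bounded in terms of $L$.
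\end{lemma}

\begin{proof}
We use the following consequence of the strong stable manifold and $C^r$ section theorems (\cite{HPS}, \cite[Section 3]{KaSa}). Let a smooth diffeomorphism contract an invariant foliation with uniformly smooth leaves, and let the tangent bundle of the foliation have a dominated splitting. Then the more contracted summand is integrable and uniformly smooth along the leaves.

The first assertion holds for stable foliations. Suppose it holds for $I$. Take $B$ as in the definition of extremality, and $A$ on which all forms of $I$ are negative. For small $\eps>0$, the element $B+\eps A$ contracts $E^I$, and by \eqref{eq:subexp} it contracts $E^{I'}$ faster than $E^\beta$. This gives $W^{I'}$ and its smoothness inside $W^I$, hence the first assertion for $I'$. The last assertion holds at a small scale by transversality, and at every scale after contracting by $\tau(tA)$.
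\end{proof}

\section{Full support of the SRB measure}\label{sec:support}

\subsection{Invariant sets along one-dimensional leaves}

Let $W$ be an invariant continuous foliation with uniformly smooth leaves, uniformly expanded by some $A\in\R^\kappa$. Let $Z\ne\M$ be a closed invariant set; by transitivity it is nowhere dense. Call $y$ a \emph{crossing point} of $Z$ if, for every $\eps>0$, we have $W_\eps(y')\cap Z\neq\emptyset$ for all $y'\in\M$ close enough to $y$.

\begin{lemma}\label{lem:line}
If $\dim W=1$, each leaf contains at most one crossing point of $Z$.
\end{lemma}

\begin{proof}
Let $J(A,x)$ be the norm of $d\tau(A)$ along $W$ at $x$. For $y\in W(x)$, the limit
\[
\rho_x(y)=\lim_{n\to\infty}J(-nA,y)/J(-nA,x)
\]
exists and is positive, since $\log J(-A,\cdot)$ is Lipschitz along the leaves. Up to a constant factor, the measure $\rho_x(y)\,dy$ depends only on the leaf. Commutativity gives
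\[
\rho_{\tau(A')x}(\tau(A')y)\,J(A',y)=\rho_x(y)\,J(A',x)\qquad\text{for all }A'\in\R^\kappa .
\]
So the action preserves the ratio of the measures of two intervals of a leaf.

Suppose that $x$ lies in a bounded component of $W(x)\setminus Z$. It cuts this component into two intervals. Let $q(x)\in(0,1]$ be the smaller of their measures divided by the larger. Then $\{q>1/2\}$ and $\{q<1/2\}$ are disjoint invariant Borel sets.

Assume that one leaf contains two crossing points $y_1\ne y_2$. Take a foliation box around the segment $[y_1,y_2]$, so thin that every plaque meets $Z$ near $y_1$ and near $y_2$. Since $Z$ is closed and nowhere dense, there is a nonempty open set of plaques each of which contains a whole bounded component of the complement of $Z$ in its leaf. Each such plaque contains an interval where $q>1/2$ and an interval where $q<1/2$. By the Kuratowski--Ulam theorem \cite[8.41]{Kec}, neither of the two sets is meagre. But an invariant Borel set of a transitive action is meagre or comeagre \cite[8.46]{Kec}, and two disjoint sets cannot both be comeagre.
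\end{proof}

Suppose now that the unstable leaves of a chamber $\W$ are subfoliated by $W$ and by a complementary invariant foliation $W'$, possibly the foliation by points. On a ball of uniform radius around $y\in\M$, define a map $\theta_y$ with values in $W_{\rm loc}(y)$: slide along $W^{ws}$ to $W^u_{\rm loc}(y)$, and then along $W'$ to $W_{\rm loc}(y)$. The point $\theta_y(z)$ is continuous in $(y,z)$, and $\theta_y$ is the identity on $W_{\rm loc}(y)$.

\begin{lemma}\label{lem:cross}
Assume that $\dim W=1$ and $W'(y)\cap U(\W)=\emptyset$. If $\theta_y(z)=y$ and $\theta_y$ is injective on a small arc $W_r(z)$, then $z$ is a crossing point of $\M\setminus U(\W)$. In particular $y$ is one.
\end{lemma}

\begin{proof}
Since $U(\W)$ is a union of weak stable leaves, it does not meet $\theta_y^{-1}(y)$. For $\eps<r$, the map $\theta_y$ sends the endpoints of $W_\eps(z)$ to opposite sides of $y$. The same holds for $W_\eps(z')$ when $z'$ is near $z$, so this arc meets $\theta_y^{-1}(y)$.
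\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:support} under condition \textup{(2)}]
Choose $\W$ with $\dim E_u=1$ and put $Z=\M\setminus U(\W)$. By Lemmas~\ref{lem:line} and~\ref{lem:cross} with $W=W^u$, the set $Z$ meets each unstable leaf at most once. It is therefore locally a single weak stable plaque, so it is a compact submanifold tangent to $E_0\oplus E_s$. For $A\in\W$ and large $t$, the map $\tau(tA)$ sends $Z$ onto itself and shrinks its volume. Hence $Z=\emptyset$. Lemma~\ref{lem:attr}(2) gives $\Lambda(-\W)\subset\Lambda(\W)$, and Lemma~\ref{lem:attr}(3) concludes.
\end{proof}

\emph{For the rest of this section we assume condition \textup{(1)}.} Let $\beta\in\Delta$, and let $B\in\ker\beta$ satisfy $\gamma(B)\neq0$ for all $\gamma\in\Delta\setminus\{\pm\beta\}$. Then $B$ lies in the closure of exactly two chambers $\W_\pm$, with $\pm\beta>0$ on $\W_\pm$. Put $I_\pm=\{\gamma\,|\,\pm\gamma(B)>0\}$. The unstable bundle of $\W_+$ is $E^\beta\oplus E^{I_+}$, and the stable bundle of $\W_-$ is $E^\beta\oplus E^{I_-}$. The form $\beta$ is extremal in both $\{\beta\}\cup I_\pm$, so the sets $I_\pm$ are admissible. Define
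\[
Z_{\beta,B}:=\{y\in\M\,|\,W^{I_+}(y)\cap U(\W_+)=\emptyset\}.
\]
This is a closed invariant union of leaves of $W^{I_+}$. From now on, $\theta_y$ refers to $\W=\W_+$, $W=W^\beta$ and $W'=W^{I_+}$.

\begin{lemma}\label{lem:onepoint}
The set $Z_{\beta,B}$ meets each leaf of $W^\beta$ at most once. It is empty if $-\beta\notin\Delta$.
\end{lemma}

\begin{proof}
If $-\beta\in\Delta$, then $\dim E^\beta=1$ and Lemmas~\ref{lem:line} and~\ref{lem:cross} apply. Otherwise $W^{I_+}$ is the unstable foliation of $\W_-$. If $Z_{\beta,B}$ were nonempty, the disjoint sets $Z_{\beta,B}$ and $\Lambda(\W_+)$ would both contain $\Lambda(\W_-)$, by Lemma~\ref{lem:attr}(1).
\end{proof}

\subsection{Uniform growth of the leaves}

For a subset $P$ of a leaf of $W^I$, let $N(P)$ be the least number of unit balls of the leaf needed to cover $P$.

\begin{prop}\label{prop:growth}
There are numbers $D_\beta>0$, $\beta\in\Delta$, with the following property. Let $I$ be admissible, let $A$ satisfy $\beta(A)>0$ for all $\beta\in I$, and let $r>0$. Then, uniformly in $x\in\M$,
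\[
\lim_{t\to+\infty}\frac1t\log N\big(\tau(tA)W^I_r(x)\big)=\sum_{\beta\in I}D_\beta\,\beta(A).
\]
\end{prop}

We write $f\lesssim g$ if $f\leq e^{o(t)}g$, and $f\approx g$ if both $f\lesssim g$ and $g\lesssim f$. The term $o(t)$ is uniform in the points and sets involved, but may depend on radii and on bounds for lengths of paths.

The leaves have bounded geometry, so an $L$-Lipschitz map between leaves multiplies $N$ by at most $C(1+L)^{\dim\M}$. By \eqref{eq:subexp}, for $P$ in a leaf of $W^\beta$,
\begin{equation}\label{eq:wall}
N(\tau(tA)P)\approx N(\tau(tA')P)\qquad\text{if }\beta(A)=\beta(A').
\end{equation}
Let $h$ be a holonomy along $W^{I_+}$ between two leaves of $W^\beta$, which moves the points of $P$ along paths of bounded length. Then
\begin{equation}\label{eq:hol}
N(\tau(tA)hP)\approx N(\tau(tA)P).
\end{equation}
Indeed, by \eqref{eq:wall} we may replace $A$ by $A-cB$ with $c$ large. This element contracts $W^{I_+}$, so the paths remain of bounded length, and we apply the last assertion of Lemma~\ref{lem:fol}.

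\begin{proof}[Proof of Proposition~\ref{prop:growth}]
We begin with $I=\{\beta\}$. Choose $B$ as above. By \eqref{eq:wall} it suffices to treat one element $A\in\W_+$. Write $N_t(x,r)=N(\tau(tA)W^\beta_r(x))$ and $\Lambda=\Lambda(\W_+)$. Since $\Lambda$ is a union of leaves of $W^\beta$, the function $m(t)=\sup_{y\in\Lambda}N_t(y,1)$ is submultiplicative. Hence $m(t)\approx e^{Dt}$, and $D>0$ because $W^\beta$ is expanded. Put $D_\beta=D/\beta(A)$. We have to show that $N_t(x,r)\approx e^{Dt}$ on all of $\M$.

\smallskip
\textbf{First step: nearby discs.} We claim that there is $\delta\in(0,1)$ such that each $r\in(0,\delta]$ admits $\eps(r)>0$ with
\begin{equation}\label{eq:near}
N_t(y',r/2)\lesssim N_t(y,r)\qquad\text{whenever }d(y,y')<\eps(r).
\end{equation}
Take $\delta$ much smaller than the scale of the local product structure, and put $P=W^\beta_r(y)$. As $d(y,y')\to0$, the map $\theta_{y'}|_P$ becomes uniformly close to the identity in plaque coordinates. By a degree argument, $\theta_{y'}(P)\supset W^\beta_{r/2}(y')$ if $\eps(r)$ is small.

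Split $P$ into at most $CN_t(y,r)$ sets $Q$ such that $\tau(tA)Q$ has leafwise diameter at most $\delta$. It suffices to show that $N(\tau(tA)\theta_{y'}Q)\lesssim1$. Let $Q_1\subset W^u_{\rm loc}(y')$ be the image of $Q$ by weak stable holonomy. At all times in $[0,t]$, the image of $Q$ has diameter $O(\delta)$ and the images of the holonomy paths have length $O(\delta)$. By the local product structure and continuity in time, $\tau(tA)Q_1$ has diameter $O(\delta)$ in its unstable leaf. Project $Q_1$ along $W^{I_+}$ to the $W^\beta$-leaf of one of its points, and call the image $Q_2$. Then $\tau(tA)Q_2$ has bounded diameter. The set $\theta_{y'}Q$ is obtained from $Q_2$ by a $W^{I_+}$-holonomy along paths of bounded length, so \eqref{eq:hol} proves the claim.

\smallskip
\textbf{Second step: lower bound.} Let $r\leq\delta$ and let $x_0$ be typical for $\W_+$. We can choose finitely many $A_i\in\W_+$ such that
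\[
\tau(A_i)W^\beta_{r/2}(x_0)\supset W^\beta_\delta(\tau(A_i)x_0),
\]
and such that each $y\in\Lambda$ is within $\eps(\delta)$ of some $\tau(A_i)x_0$. By \eqref{eq:near},
\[
m(t)\lesssim\sup_{y\in\Lambda}N_t(y,\delta/2)\lesssim\max_iN_t(\tau(A_i)x_0,\delta)\lesssim N_t(x_0,r/2).
\]
Apply this to a finite $\eps(r)$-dense set of typical points. Using \eqref{eq:near} again, we get $e^{Dt}\lesssim N_t(x,r)$ uniformly in $x\in\M$.

\smallskip
\textbf{Third step: upper bound.} Call an open set $O$ \emph{good} if, for some $\rho>0$, we have $N_t(y,\rho)\lesssim e^{Dt}$ uniformly in $y\in O$. A neighbourhood of $\Lambda$ is good by \eqref{eq:near}. If $O$ is good, so is $\tau(-A)O$. By \eqref{eq:hol}, so is the set of points joined to $O$ by a path of length less than $1$ in a leaf of $W^{I_+}$. Good sets therefore cover $\M\setminus Z_{\beta,B}$, and each compact subset of $\M\setminus Z_{\beta,B}$ lies in a good set.

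Choose $\eta>0$ such that $\tau(A)$ maps $W^\beta$-balls of radius $\eta$ into unit balls. There is an open set $O\supset Z_{\beta,B}$ such that $O\cap W^\beta_1(x)$ has leafwise diameter less than $\eta$ for every $x$. Otherwise, by compactness, two distinct points of $Z_{\beta,B}$ would lie on one leaf, contrary to Lemma~\ref{lem:onepoint}. The set $\M\setminus O$ lies in a good set, with some radius $\rho$, and $W^\beta_1(x)\setminus O$ is covered by boundedly many $\rho$-balls centred in $\M\setminus O$. Thus $S(t)=\sup_{x\in\M}N_t(x,1)$ satisfies
\[
S(t)\leq e^{Dt+o(t)}+S(t-1).
\]
Summing gives $S(t)\lesssim e^{Dt}$. This settles the case $I=\{\beta\}$.

\smallskip
\textbf{Fourth step: general $I$.} Since $A$ expands $W^I$,
\[
C^{-1}\vol\big(\tau(tA)W^I_r(x)\big)\leq N\big(\tau(tA)W^I_r(x)\big)\leq C_r\vol\big(\tau(tA)W^I_{2r}(x)\big).
\]
We may thus work with leafwise volumes, and with small $r$. We use induction on $|I|$. Let $\beta$ be extremal in $I$, put $I'=I\setminus\{\beta\}$, and denote by $J^I_t$ the Jacobian of $\tau(tA)$ on $E^I$. Up to a bounded factor, $J^I_t=J^\beta_tJ^{I'}_t$.

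For $y\in W^{I'}_1(z)$ we have $J^\beta_t(y)\approx J^\beta_t(z)$. Indeed, by \eqref{eq:subexp} we may add to $A$ an element of $\ker\beta$ so that the sum contracts $W^{I'}$. The orbits of $y$ and $z$ then converge exponentially, and $\log J^\beta_1$ is uniformly continuous. As $W^{I'}$ is uniformly smooth inside $W^I$, Fubini's theorem gives
\[
\vol\Big(\tau(tA)\bigcup_{z\in W^\beta_r(x)}W^{I'}_r(z)\Big)\approx\int_{W^\beta_r(x)}J^\beta_t(z)\,\vol\big(\tau(tA)W^{I'}_r(z)\big)\,dz .
\]
The union on the left lies between two balls of $W^I(x)$ with radii comparable to $r$. The statement for $I$ therefore follows from those for $I'$ and $\{\beta\}$.
\end{proof}

\subsection{Entropy and proof of Theorem~\ref{thm:support}}

For Anosov $A$ put $\Sigma(A)=\sum_{\beta(A)>0}D_\beta\,\beta(A)$.

\begin{lemma}\label{lem:entropy}
Let $A\in\W$ and $\Lambda=\Lambda(\W)$. Let $I\subset\{\beta\,|\,\beta(A)<0\}$ be admissible, and suppose that $\Lambda\cap W^s_{\rm loc}(x)\subset W^I_1(x)$ for all $x\in\Lambda$. Then
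\[
\Sigma(A)\leq\sum_{\beta\in I}D_\beta\,|\beta(A)| .
\]
In particular $\Sigma(A)=\Sigma(-A)$ for every Anosov $A$.
\end{lemma}

\begin{proof}
The maps $\tau(A)|_\Lambda$ and $\tau(-A)|_\Lambda$ have the same topological entropy $h_\Lambda$. Take a small unstable ball in $\Lambda$. If the images of two of its points under $\tau(nA)$ are at leafwise distance at least $1$, then their orbits are a definite distance apart in $\M$ at some time in $\{0,\dots,n\}$. Proposition~\ref{prop:growth} gives $h_\Lambda\geq\Sigma(A)$.

For small $\eta>0$, cover $\Lambda$ by finitely many $\eta$-balls centred at points $x\in\Lambda$. A point of $\Lambda$ in such a ball lies in $W^{wu}_{C\eta}(z)$ for some $z\in W^s_{\rm loc}(x)$. Since $\Lambda$ is a union of weak unstable leaves, $z\in\Lambda$, and so $z\in W^I_1(x)$. The maps $\tau(-nA)$, $n\geq 0$, are uniformly Lipschitz along $W^{wu}$. Hence the preimages of $\eta$-nets of the sets $\tau(-nA)W^I_1(x)$ form an $(n,C'\eta)$-spanning set for $\Lambda$ under $\tau(-A)$. Proposition~\ref{prop:growth} gives $h_\Lambda\leq\sum_{\beta\in I}D_\beta|\beta(A)|$.

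The choice $I=\{\beta\,|\,\beta(A)<0\}$ is always allowed and yields $\Sigma(A)\leq\Sigma(-A)$. Exchanging $A$ and $-A$ gives equality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:support} under condition \textup{(1)}]
Any two chambers are joined by a chain of chambers in which consecutive ones share a wall. By Lemma~\ref{lem:attr}(3), it suffices to prove $\Lambda(\W)\subset\Lambda(\W')$ whenever $\W$ and $\W'$ share a wall. Suppose that this fails. Then $\Lambda:=\Lambda(\W)$ is disjoint from $U(\W')$, by Lemma~\ref{lem:attr}(2).

Let $\beta$ be the unit form vanishing on the wall and positive on $\W'$. If $\beta\notin\Delta$, the unstable leaves of $\W'$ lie in those of $\W$. Lemma~\ref{lem:attr}(1) would then give $\Lambda\supset\Lambda(\W')$, which is impossible. So $\beta\in\Delta$. Taking a generic $B$ in the wall, we have $\W'=\W_+$ and $\W=\W_-$. Since $\Lambda$ is a union of leaves of $W^{I_+}$, it lies in $Z_{\beta,B}$. By Lemma~\ref{lem:onepoint}, $-\beta\in\Delta$, and therefore $\dim E^\beta=1$.

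Let $x,x'\in\Lambda$ be close points of a local stable leaf of $\W_-$, and put $z=W^\beta(x)\cap W^{I_-}(x')$. The leaves of $W^{I_-}$ lie in stable leaves of $\W_+$. So on $W^\beta_{\rm loc}(z)$, the map $\theta_{x'}$ is the $W^{I_-}$-holonomy to $W^\beta_{\rm loc}(x')$. It is injective and sends $z$ to $x'$. By Lemma~\ref{lem:cross}, both $x$ and $z$ are crossing points of $\M\setminus U(\W_+)$. Lemma~\ref{lem:line} forces $z=x$, that is, $x'\in W^{I_-}_{\rm loc}(x)$.

We can thus apply Lemma~\ref{lem:entropy} with $A\in\W_-$ and $I=I_-$. It gives
\[
\Sigma(A)\leq\Sigma(-A)-D_\beta|\beta(A)|<\Sigma(-A)=\Sigma(A),
\]
a contradiction.
\end{proof}

\section{Transitive actions with a proper attractor}\label{sec:example}

\subsection{The construction}\label{sec:construction}

Let $K$ be a number field whose ring of integers $\mc O$ has unit rank $\kappa\geq2$. Let $\sigma_j:K\to K_j\in\{\R,\C\}$, $0\leq j\leq\kappa$, be its archimedean places, and put $V=K_1\times\dots\times K_\kappa$. Then $\mathbb T=(K_0\times V)/\mc O$ is a torus. Let $G\subset\mc O^\times$ be a torsion-free subgroup of finite index. Choose a homomorphism $\psi:G\to\R^{\kappa-1}$ such that $\ell=(\log|\sigma_0|,\psi)$ embeds $G$ as a lattice in $\R^\kappa$.

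Define linear forms $\chi_j$ on $\R^\kappa=\R\times\R^{\kappa-1}$ by $\chi_j(\ell(u))=\log|\sigma_j(u)|$, so that $\chi_0(t,s)=t$. By Dirichlet's unit theorem, the only linear relation among these forms is $\sum_j[K_j:\R]\chi_j=0$. It has at least three terms, so
\begin{equation}\label{eq:nonzero}
\chi_j(0,\cdot)\neq0\qquad\text{for all }j\geq1 .
\end{equation}

Let $\mathbf H=\{(z,y)\in K_0\times\R_{>0}\}$ be hyperbolic space of dimension $2$ or $3$, with geodesic flow $g_t$ on its unit tangent bundle $S\mathbf H$. The group $\Gamma=\mc O\rtimes G$ acts on $\mathbf H\times V\times\R^{\kappa-1}$ by
\[
(m,u)\cdot(z,y,v,s)=\Big(\sigma_0(u)z+\sigma_0(m),\ |\sigma_0(u)|y,\ \big(\sigma_j(u)v_j+\sigma_j(m)\big)_{j\geq1},\ s+\psi(u)\Big).
\]
This action is free, proper and cocompact: the coordinates $(\log y,s)$ make the quotient $\mc N$ a bundle over $\R^\kappa/\ell(G)$ with fibre $\mathbb T$. Since $\Gamma$ acts on $\mathbf H$ by isometries, we may define
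\[
\M:=\Gamma\backslash\big(S\mathbf H\times V\times\R^{\kappa-1}\big),\qquad \tau(t,s)(w,v,s'):=(g_tw,v,s'+s).
\]
Then $\M$ is a sphere bundle over $\mc N$, and $\tau$ is a locally free analytic action of $\R^\kappa$ on it.

\begin{lemma}\label{lem:anosov}
Suppose that $t\ne0$, and that $\chi_j(t',s)\neq0$ for all $j\geq1$ and $|t'|\leq|t|$. Then $(t,s)$ is Anosov. Such elements exist, and no element $(0,s)$ is Anosov.
\end{lemma}

\begin{proof}
Use the Sasaki metric on $S\mathbf H$, the Euclidean metric on $\R^{\kappa-1}$, and the norm $e^{-\chi_j(\log y,s')}|dv_j|$ in the direction $K_j$. The resulting metric is $\Gamma$-invariant. Let $F_s,F_u$ be the stable and unstable bundles of $g_t$. The splitting
\[
T\M=E_0\oplus F_s\oplus F_u\oplus K_1\oplus\dots\oplus K_\kappa
\]
is well defined and invariant. If $t\neq0$, the flow of $(t,s)$ contracts one of $F_s,F_u$ and expands the other. If $t=0$, it is isometric on both, so $(0,s)$ is not Anosov.

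The function $\log y$ is $1$-Lipschitz on $\mathbf H$. Under $\tau(rt,rs)$, $r>0$, it thus changes by $rt'$ for some $t'$ with $|t'|\leq|t|$. The norm on $K_j$ is multiplied by $e^{-r\chi_j(t',s)}$. By hypothesis, $\chi_j(t',s)$ has constant sign and is bounded away from zero for $|t'|\leq|t|$. So each $K_j$ is uniformly contracted or uniformly expanded. By \eqref{eq:nonzero}, the hypothesis holds for generic $s$ and all small $t\neq0$.
\end{proof}

\subsection{Transitivity and SRB measures}

Let $c:\M\to[-1,1]$ be the vertical component $d(\log y)(w)$ of the unit vector $w$. The sets $\Lambda_\pm=\{c=\pm1\}$ are invariant sections of $\M\to\mc N$, of codimension $[K_0:\R]$.

\begin{prop}\label{prop:example}
Assume that $\sigma_0(G)$ is dense in $K_0^\times$. Then every invariant Borel set has zero or full Lebesgue measure, and almost every orbit is dense. For every chamber $\W$, the supports of $\mu_{\W}$ and $\mu_{-\W}$ are $\Lambda_+$ and $\Lambda_-$, in some order. All invariant probability measures are carried by $\Lambda_+\cup\Lambda_-$, and $\tau$ is not positively transitive.
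\end{prop}

\begin{proof}
Where $|c|<1$, the geodesic through $w$ has two endpoints $z_\pm\in K_0$. The map
\[
(w,v,s)\mapsto\big((z_+,v),\,z_+-z_-\big)\in(K_0\times V)\times K_0^\times
\]
is a smooth $\Gamma$-equivariant fibration, and its fibres are the $\R^\kappa$-orbits. Up to null sets, invariant functions on $\M$ therefore correspond to functions $f$ on $\mathbb T\times K_0^\times$ such that
\[
f(ux,\sigma_0(u)\zeta)=f(x,\zeta)\qquad\text{for all }u\in G .
\]
Let such an $f$ be bounded and measurable. Expand it as $\sum_\xi f_\xi(\zeta)\xi(x)$ over the characters of $\mathbb T$. Invariance reads $f_{\xi\circ u}(\zeta)=f_\xi(\sigma_0(u)\zeta)$. By density there are distinct $u_n\in G$ with $\sigma_0(u_n)\to1$. For $\xi\neq1$ the characters $\xi\circ u_n$ are distinct, because multiplication by a nonzero element of $\mc O$ maps $\mathbb T$ onto itself. For compact $Q\subset K_0^\times$, Bessel's inequality gives
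\[
\sum_n\int_Q|f_\xi(\sigma_0(u_n)\zeta)|^2\,d\zeta\leq|Q|\,\|f\|_\infty^2 .
\]
The terms of this series tend to $\int_Q|f_\xi|^2$, so $f_\xi=0$. Thus $f$ depends on $\zeta$ only. Being invariant under a dense subgroup of $K_0^\times$, it is constant. This proves the first assertion. Applied to the saturations of a countable basis of open sets, it shows that almost every orbit is dense.

The function $c$ is invariant under $\tau(0,s)$. Along a non-vertical geodesic we have $y=y_0/\cosh(t-t_0)$, so $c=-\tanh(t-t_0)$ is strictly decreasing. Hence every invariant probability measure is carried by $\Lambda_+\cup\Lambda_-$. By Lemma~\ref{lem:anosov}, $t$ has constant sign on each chamber $\W$; say $t>0$. No element of $\W$ sends a point of $\{c<0\}$ into $\{c>0\}$, so $\tau$ is not positively transitive.

Since $c$ is nonincreasing, the stable leaves through $\Lambda_+$ stay in $\Lambda_+$. On $\Lambda_+\cong\mc N$ the action is by translation of $(\log y,s)$, and the stable leaves are linear subspaces of the fibres $\mathbb T$. The volume $dz\,dv\,d(\log y)\,ds$ descends to $\mc N$ because units have norm $\pm1$. It is invariant and has smooth conditionals on the stable leaves. By uniqueness of the SRB measure, its normalization is $\mu_\W$. The same argument applies to $-\W$ and $\Lambda_-$.
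\end{proof}

\subsection{Proof of Theorem~\ref{thm:example}}\label{sec:proofexample}

Let $K$ be a totally real cubic field, so that $\kappa=2$ and $\dim\M=6$. Let $G$ be generated by fundamental units $u_1,u_2$, with the sign of $u_1$ chosen so that $\sigma_0(u_1)<0$. The map $\log|\sigma_0|$ is injective on $G\cong\Z^2$, so its image is dense in $\R$. The squares of elements of $\sigma_0(G)$ are therefore dense in $\R_{>0}$, and $\sigma_0(G)$ is dense in $\R^\times$. Proposition~\ref{prop:example} gives (1) and (2).

We have $\chi_1(0,s)=-\chi_2(0,s)$. By the proof of Lemma~\ref{lem:anosov}, the four elements $(\pm\eps,\pm1)$ are Anosov for small $\eps>0$. Their stable bundles are the four sums $F_s\oplus K_j$ and $F_u\oplus K_j$, $j=1,2$. This proves (3). For $\kappa>2$, take the product with the translation action of $\R^{\kappa-2}$ on $\R^{\kappa-2}/\Z^{\kappa-2}$.

This example has a non-transitive double cover, obtained by keeping only the units with $\sigma_0(u)>0$. For the last assertion of the theorem we use a complex place instead. Let $K$ be generated by a root of $X^5-4X+2$. It has three real places and one complex place $\sigma_0$, so $\kappa=3$, $\dim\M=10$, and $\Lambda_\pm$ have codimension two. We claim that $\sigma_0(G)$ is dense in $\C^\times$ for every choice of $G$.

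Otherwise the rank four group $L=\exp^{-1}(\sigma_0(G))$ is not dense in $\C$, so some nonzero real linear form maps $L$ into $\Z$. Its kernel is a line containing three $\Q$-independent elements $y_1,y_2,y_3$ of $L$. On this line $\bar y=\omega y$ for some $\omega$ of modulus one, so the six numbers $e^{y_i}$, $e^{\omega y_i}$ are algebraic. The six exponentials theorem \cite[Chapter II]{Lang} says that this is impossible when $1$ and $\omega$ are $\Q$-independent. Hence $\omega=\pm1$, and some $u\in G\setminus\{1\}$ has $\sigma_0(u)\in\R$ or $|\sigma_0(u)|=1$. Such a $u$ is irrational, so it generates $K$, whose degree is prime. The first case would make $\sigma_0$ real. In the second case $u$ is conjugate to $u^{-1}$, so it has even degree. Both are absurd, which proves the claim.

Finally, $S\mathbf H$ is simply connected here. So every connected finite cover of $\M$ is covered by the manifold obtained from $n\mc O\rtimes G^n$, for some $n\geq1$. The proof of Proposition~\ref{prop:example} applies unchanged with $n\mc O$ in place of $\mc O$, and property (1) passes to quotients. \qed

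\section{Application to the rigidity conjecture}\label{sec:KS}

In \cite{SV}, a \emph{rank one factor} of an action of $\R^k\times\Z^l$ consists of a surjective homomorphism $p$ onto a compact extension of $\R$ or $\Z$, and a $p$-equivariant submersion $\pi$ onto a locally free, faithful action of that group. The Katok--Spatzier conjecture, as stated in \cite[Conjecture 1.7]{SV}, predicts that higher rank Anosov actions without such factors are algebraic up to finite covers. The counterexamples of \cite{Vin} require $k\geq2$, and \cite{SV} leaves open the case $k\leq1$.

\begin{prop}\label{prop:KS}
There is a transitive analytic Anosov action of $\R\times\Z$ on a closed $5$-manifold which has no rank one factor, and no finite cover of which is topologically conjugate to an algebraic action.
\end{prop}

\begin{proof}
In the cubic example of Section~\ref{sec:proofexample}, choose $\psi(u_1)=0$ and $\psi(u_2)=1$. The subgroup $\R\times\Z$ preserves $\M_0=\{s\in\Z\}$, and $\tau$ is the suspension of this action. It is thus transitive, and $(\eps,1)$ is an Anosov element. No finite cover has an invariant probability measure of full support, whereas an algebraic action preserves Haar measure.

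Let $(p,\pi)$ be a rank one factor. The kernel of $p$ is nontrivial. By uniform continuity, $\pi$ is constant on every curve contracted by an element of this kernel.

Suppose that $\ker p$ contains an element $(t,n)$ with $t\neq0$. Then $\pi$ is constant on stable and unstable horocycles. Any two points of $S\mathbf H$ are joined by a chain of these, so the lift of $\pi$ to $S\mathbf H\times V$ depends only on $v$. It is invariant under the image of $\mc O$, which is dense in $V$. So $\pi$ is constant, contradicting faithfulness.

Hence $p$ is injective on $\R\times\{0\}$ and kills some $(0,n)\neq0$. The set $\Lambda_+\cap\M_0$ is a $\mathbb T$-bundle over the circle $\R/\Z\log|\sigma_0(u_1)|$. The element $(0,n)$ contracts $K_1$ or $K_2$, whose lines are dense in the fibres, and it rotates the circle by an irrational angle. So $\pi(\Lambda_+\cap\M_0)$ is a single point, fixed by $p(\R\times\{0\})$. This contradicts local freeness.
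\end{proof}

The requirement of local freeness matters here. The function $c$ maps the action onto a flow on $[-1,1]$ with two fixed points, and the definition above does not count this as a rank one factor.

\begin{thebibliography}{MMV}
\bibitem[AD]{AD} F. Alcalde Cuesta and F. Dal'Bo, \emph{Remarks on the dynamics of the horocycle flow for homogeneous foliations by hyperbolic surfaces}, arXiv:1410.7181.
\bibitem[BM]{BM} T. Barbot and C. Maquera, \emph{Transitivity of codimension one Anosov actions of $\R^k$ on closed manifolds}, Ergodic Theory Dynam. Systems 31 (2011), 1--22.
\bibitem[CRH]{CRH} P. D. Carrasco and F. Rodriguez-Hertz, \emph{Equilibrium states for center isometries}, arXiv:2103.07323.
\bibitem[FW]{FW} J. Franks and R. Williams, \emph{Anomalous Anosov flows}, in Lecture Notes in Math. 819, Springer, 1980.
\bibitem[GGW]{GGW} Y. Guedes Bonthonneau, C. Guillarmou and T. Weich, \emph{SRB measures for Anosov actions}, arXiv:2103.12127.
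\bibitem[HPS]{HPS} M. Hirsch, C. Pugh and M. Shub, \emph{Invariant manifolds}, Lecture Notes in Math. 583, Springer, 1977.
\bibitem[Hum]{Hum} T. Humbert, \emph{Measure of maximal entropy for minimal Anosov actions}, arXiv:2503.03457.
\bibitem[KaSa]{KaSa} B. Kalinin and V. Sadovskaya, \emph{On classification of resonance-free Anosov $\Z^k$ actions}, Michigan Math. J. 55 (2007); arXiv:math/0608562.
\bibitem[KS]{KS} A. Katok and R. Spatzier, \emph{Differential rigidity of Anosov actions of higher rank abelian groups and algebraic lattice actions}, Proc. Steklov Inst. Math. 216 (1997).
\bibitem[Kec]{Kec} A. Kechris, \emph{Classical descriptive set theory}, Springer, 1995.
\bibitem[Lan]{Lang} S. Lang, \emph{Introduction to transcendental numbers}, Addison-Wesley, 1966.
\bibitem[LMV]{LMV} R. R. Lopes, C. Maquera and R. Var\~ao, \emph{Anosov actions: minimality of foliations or suspension action}, arXiv:2505.24598.
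\bibitem[MMV]{MMV} M. Mart\'inez, S. Matsumoto and A. Verjovsky, \emph{Horocycle flows for laminations by hyperbolic Riemann surfaces and Hedlund's theorem}, arXiv:0711.2307.
\bibitem[SV]{SV} R. Spatzier and K. Vinhage, \emph{Cartan actions of higher rank abelian groups and their classification}, J. Amer. Math. Soc. 37 (2024); arXiv:1901.06559.
\bibitem[Vin]{Vin} K. Vinhage, \emph{Instability for rank one factors of product actions}, J. Mod. Dyn. 21 (2025), 607--620.
\end{thebibliography}

\end{document}
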